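\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.2in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\im}{\mathrm{i}}
\newcommand{\de}{\partial}
\newcommand{\tU}{\widetilde U}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\dv}{div}
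\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\spn}{span}

\title[Long-wave instability of vortex pairs]
{Long-wave Instability of Travelling Vortex Pairs for the 3D Euler Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study straight counter-rotating vortex pairs under three-dimensional perturbations of long axial wavelength. In 1970 Crow predicted, from a filament model, that such a pair is unstable to long symmetric undulations. We prove this instability for the Euler equations themselves, without assuming that the cores are thin. Under an explicit condition on the planar flow, every sufficiently small axial wavenumber $k$ carries a growing normal mode with eigenvalue $\sigma_*k+o(k)$, where $-\sigma_*^2$ is the lowest eigenvalue of a compact self-adjoint operator. The condition holds for every pair that is a nondegenerate planar energy maximizer. We verify it for the Lamb--Chaplygin dipole, for symmetric pairs of Morse index one with a convex vorticity function, and for concentrated pairs. Smooth concentrated pairs are also shown to be nonlinearly unstable in $L^2$.
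\end{abstract}

\maketitle

\section{Introduction}

We consider the incompressible Euler equations
\begin{equation}\label{Euler}
\de_tV+V\cdot\nabla V+\nabla P=0,\qquad \dv V=0,\qquad (x,y,z)\in\RR^3,
\end{equation}
near two straight vortex columns of opposite sign, parallel to the $z$-axis, that travel together in the $x$-direction with speed $c>0$. In the moving frame this is a steady planar flow $V=(U(x,y),0)$, with
\begin{equation}\label{base}
U=\nabla^\perp\psi,\qquad \psi=G\omega-cy,\qquad \nabla^\perp=(\de_y,-\de_x).
\end{equation}
Here $G=(-\Delta)^{-1}$ is the convolution with $-\frac1{2\pi}\log|\bx|$, and $\bx=(x,y)$. We call $(\omega,c)$ a \emph{vortex pair} if
\begin{enumerate}[label=(P\arabic*)]
\item $\omega\not\equiv0$ is Lipschitz, odd in $y$, nonnegative for $y>0$, and has compact support $\Sigma$;
\item $\nabla\omega=m\nabla\psi$, where $m\ge0$ is bounded, even in $y$, and zero outside $\Sigma$.
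\end{enumerate}
The usual case is $\omega=F(\psi)$ and $m=F'(\psi)$ in $\{y>0\}$, with $F$ nondecreasing. The best known example is the Lamb--Chaplygin dipole \cite{MvH}. In polar coordinates $(r,\vartheta)$ it is
\begin{equation}\label{Lamb}
\psi=\begin{cases}-\dfrac{2c\,J_1(jr)}{jJ_0(j)}\sin\vartheta,& r\le1,\\[8pt] -c\,(r-r^{-1})\sin\vartheta,& r\geq 1,\end{cases}
\qquad m=j^2\mathbf 1_{\{r<1\}},\qquad \omega=m\psi,
\end{equation}
where $j$ is the first positive zero of the Bessel function $J_1$. We ask whether vortex pairs are unstable to perturbations that vary slowly along the columns.

\subsection{Historical background and comparison with earlier work}

\subsection*{Vortex pairs in the plane}
Large families of vortex pairs were constructed by Norbury \cite{Norbury}, Turkington \cite{Turkington}, Burton \cite{Burton}, Yang \cite{Yang}, and Smets and Van Schaftingen \cite{SVS}. Many of them maximize the kinetic energy under constraints that the planar dynamics preserves. This leads to orbital stability under symmetric planar perturbations, as shown by Burton, Nussenzveig Lopes and Lopes Filho \cite{BNL} for maximizers among rearrangements, and by Abe and Choi \cite{AC} for the dipole \eqref{Lamb}.

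\subsection*{The effect of the third dimension}
The trailing vortices of an aircraft develop long undulations, symmetric about the plane between them, which grow until the two vortices touch. Crow \cite{Crow} explained this by treating the vortices as filaments and cutting off the divergent Biot--Savart integral. The cutoff was later related to the core structure by matched asymptotics \cite{MS}; see \cite{LLW} for a survey. For the Lamb--Chaplygin dipole, whose cores are not thin, a similar mode was computed numerically by Billant, Brancher and Chomaz \cite{BBC}.

The mathematical results on this instability concern model equations. Klein, Majda and Damodaran \cite{KMD} formally derived a system for nearly parallel filaments, which has been studied in \cite{KPV,BFM}. For the Euler equations, the short-wave method of Friedlander and Vishik \cite{FV} and of Lifschitz and Hameiri \cite{LH} detects growth near hyperbolic and strained elliptic stagnation points. That growth comes from rapidly oscillating data and does not produce an eigenvalue. Normal modes have been analyzed for a single axisymmetric column, where variables separate: Gallay and Smets \cite{GS} proved spectral stability for a large class of profiles, and Albritton and O\.za\'nski \cite{AO} proved instability for columns with axial flow.

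\subsection*{Comparison with our results}
To the best of our knowledge, Crow's instability has not been proved for any vortex pair that solves the Euler equations. We prove it under a condition on the planar flow alone. In particular, a nondegenerate energy maximum, which is the source of planar stability, forces three-dimensional instability.

The method comes from the study of viscous periodic shear flows by Colombo, Dolce, Montalto and Ventura \cite{CDMV} and, on the $\beta$-plane, by Chen, Dai, Wang and Wang \cite{CDWW}. There the long-wave operator contains a term of size one over the wavenumber. This term has rank one, and an exact cancellation makes the coupling back to its mode small enough to compensate for it. We find the same structure in the translation mode of a vortex pair. The conclusion resembles the transverse instability of solitary waves; see \cite{RT} for a general criterion, and \cite{KR} for a formal treatment of quantized vortex pairs.

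\subsection{Main results and strategy}

Let $D=U\cdot\nabla$. A perturbation $(\hat u,w)(\bx)\,e^{\lambda t+\im kz}$ with horizontal part $\hat u$ and $k>0$ solves the linearization of \eqref{Euler} if
\begin{equation}\label{lin}
(\lambda+D)\hat u+\hat u\cdot\nabla U+\nabla\hat p=0,\qquad
(\lambda+D)w+\im k\hat p=0,\qquad \dv\hat u+\im kw=0 .
\end{equation}
By a \emph{growing mode} we mean a nonzero solution of \eqref{lin} with $\Re\lambda>0$ such that
\begin{itemize}
\item $\hat u_1,w,\hat p$ are even in $y$ and $\hat u_2$ is odd in $y$, which is the symmetry of Crow's mode;
\item $\hat u\in H^1(\RR^2)$ and $w,\hat p\in L^1\cap L^\infty(\RR^2)$;
\item $\curl\hat u$ is bounded and supported in $\Sigma$.
\end{itemize}

\subsection*{Notation}
Integrals are over $\RR^2$ unless stated otherwise, and $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2$. Subscripts $x,y$ denote derivatives. The words odd and even refer to $y$ unless $x$ is specified. We put
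\[
\tU=\nabla^\perp G\omega=U+(c,0),\qquad a=\tU_1 .
\]
A function $f$ is \emph{invariant} if $Df=\dv(fU)=0$. We write $\Pi$ for the orthogonal projection of $L^2$ onto the invariant functions, and $a_\perp=(I-\Pi)a$. The projection $\Pi$ averages over closed streamlines and vanishes on open ones.

\medskip
The planar flow enters through the compact, nonnegative, self-adjoint operator
\begin{equation}\label{defK}
\cK=m^{1/2}(I-\Pi)\,G\,(I-\Pi)m^{1/2}
\end{equation}
on odd functions in $L^2$, and through the two functions
\[
e_0=m^{1/2}\psi_x,\qquad \eta=(I-\Pi)(m^{1/2}y).
\]
Translation invariance gives $\cK e_0=e_0$. Moreover $\eta\neq0$ and $\langle\eta,e_0\rangle=0$; see Section \ref{sec:op}. Our hypothesis is
\begin{equation}\label{H}\tag{H}
\ker(I-\cK)=\spn\{e_0\}\qquad\text{and}\qquad M:=\big\langle\eta,(I-\cK)^{-1}\eta\big\rangle>0,
\end{equation}
where the inverse is taken on $e_0^\perp$. It follows from the stronger condition
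\begin{equation}\label{H+}\tag{H$_+$}
\ker(I-\cK)=\spn\{e_0\}\qquad\text{and}\qquad \cK\le I .
\end{equation}
The operator $\cK-I$ represents Arnold's second variation of the energy in the moving frame among rearrangements of $\omega$. Thus \eqref{H+} says that the pair is a nondegenerate maximizer, up to translation. Formally, $-M$ is the derivative of the impulse $\int y\omega$ with respect to $c$ along rearrangements.

\begin{Theorem}\label{thm1}
Let $(\omega,c)$ be a vortex pair satisfying \eqref{H}, and let $\cA$ be the compact self-adjoint operator defined in \eqref{defA}.
\begin{enumerate}[label=\emph{(\roman*)},leftmargin=*]
\item \emph{(Instability)} The lowest eigenvalue of $\cA$ is $-\sigma_*^2$, where $\sigma_*>0$ and
\begin{equation}\label{rate}
\sigma_*^2\ \geq\ \frac{\|a_\perp\|^2}{M}>0 .
\end{equation}
There is $k_0>0$ such that every $k\in(0,k_0)$ carries a growing mode, with eigenvalue
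\[
\lambda_k=\sigma_*k+o(k)\qquad\text{as } k\to0 .
\]
\item \emph{(Sharpness)} If $k_n\to0$ carry growing modes with eigenvalues $\lambda_n$, and $\lambda_n/k_n\to\sigma$ with $\Re\sigma>0$, then $-\sigma^2$ is an eigenvalue of $\cA$. In particular $0<\sigma\le\sigma_*$.
\end{enumerate}
\end{Theorem}

\begin{Theorem}\label{thm2}
Condition \eqref{H+}, and hence Theorem \ref{thm1}, holds for the following pairs.
\begin{enumerate}[label=\emph{(\alph*)},leftmargin=*]
\item The Lamb--Chaplygin dipole \eqref{Lamb}.
\item Every vortex pair with $\omega=F(\psi)$ and $m=F'(\psi)\mathbf 1_{\{\psi>\gamma\}}$ in $\{y>0\}$, such that:
\begin{itemize}
\item $F$ is continuous, vanishes on $(-\infty,\gamma]$ for some $\gamma\ge0$, and is $C^1$, convex and positive on $(\gamma,\infty)$, and either $\gamma>0$ or $F$ is strictly convex there;
\item $\psi$ is even in $x$, and $\psi_x<0$ for $x,y>0$;
\item $-\Delta-m$ has Morse index at most one on $\dot H^1_0(\{y>0\})$.
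\end{itemize}
\item The concentrated pairs of Proposition \ref{prop:conc}, which have circulations $\pm\Gamma$ and cores of fixed size centred at $(0,\pm b)$, for all large $b$. For these pairs
\begin{equation}\label{crow}
\sigma_*^2\ \ge\ (1+o(1))\,\frac{\Gamma^2\log b}{16\pi^2b^2}\qquad\text{as }b\to\infty .
\end{equation}
\end{enumerate}
\end{Theorem}

We say that a pair has \emph{regular cores} if $\omega\in C^\infty$ and $\Sigma\cap\{y\ge0\}$ is a closed topological disc in $\{y>0\}$, bounded by a streamline, on which $\psi$ has exactly one critical point, a nondegenerate maximum. Part (c) includes such pairs.

\begin{Theorem}\label{thm3}
Let a vortex pair with regular cores satisfy \eqref{H+}, and let $0<k<k_0$. On $\RR^2\times(\RR/\frac{2\pi}k\ZZ)$ there are a divergence-free field $v_0\in H^\infty$ and constants $C,\epsilon_0>0$ with the following property. For every small $\delta>0$, the solution $V$ of \eqref{Euler} with datum $(U,0)+\delta v_0$ is smooth up to a time $T_\delta\le C|\log\delta|$, and
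\[
\big\|V(T_\delta)-\overline V(T_\delta)\big\|_{L^2}\ge\epsilon_0,
\]
where $\overline V$ is the average of $V$ in $z$.
\end{Theorem}

\begin{Remark}
We comment on the meaning and scope of these results.

(1) \emph{Agreement with Crow's formula.} In the limit of long waves and thin cores, Crow's dispersion relation \cite{Crow} reduces to $\lambda^2\approx k^2\Gamma^2\log b/(16\pi^2b^2)$. This is the right-hand side of \eqref{crow} multiplied by $k^2$.

(2) \emph{The index condition.} The bound on the Morse index in (b) is the one that comes with minimization on a Nehari manifold, or with maximization under a single constraint. These are the standard ways of constructing pairs with a prescribed $F$; see \cite{Norbury,Yang,SVS}. No nondegeneracy is assumed in (b). It is part of the conclusion.

(3) \emph{What is not proved.} We do not determine the whole unstable band or the most unstable wavelength, and we do not treat viscosity. In Theorem \ref{thm3} the long-wave mode guarantees that there is an unstable eigenvalue. The perturbation $v_0$ is chosen among the fastest harmonics of the given period and need not be that mode.
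\end{Remark}

\subsection{Difficulties and new ideas}

Three points require attention.

\medskip\noindent
(1) \emph{The singular part has rank one.} For $k=0$ the translation mode $\de_xU$ is neutral. For small $k$ it enters the eigenfunction with an amplitude $1/k$ times that of the axial velocity. Following the idea of \cite{CDMV,CDWW}, we separate this direction exactly. The compensating cancellation is the balance of impulse, whose two terms both carry a factor $k$; see Lemma \ref{lem:cancel}.

\medskip\noindent
(2) \emph{There is no spectral gap.} Without viscosity, the neutral eigenvalue is embedded in the continuous spectrum of $D$, so Kato's reduction is not available. We put $\lambda=k\sigma$ and use the strong convergence of $\lambda(\lambda+D)^{-1}$ to $\Pi$, as Lin \cite{Lin} did for planar flows. Only scalars are transported in our formulation. For this reason the hyperbolic points on the boundary of the dipole \eqref{Lamb} cause no difficulty.

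\medskip\noindent
(3) \emph{The reduced problem is infinite-dimensional.} The area enclosed by each closed streamline can vary with $z$. These variations evolve on the same time scale $1/k$ as the bending of the columns, and they are coupled to it. We show that the full coupled problem is self-adjoint. One test function then gives a negative eigenvalue, and nothing needs to be known about the area waves.

\subsection{The structure of the paper}
Section \ref{sec:op} rewrites \eqref{lin} as an equation for an operator $\cT_k(\sigma)$. Section \ref{sec:erg} shows that this operator converges in norm as $k\to0$. Section \ref{sec:red} reduces the limit to $\cA$ and proves Theorem \ref{thm1}. Theorems \ref{thm2} and \ref{thm3} are proved in Sections \ref{sec:ex} and \ref{sec:nl}.

\section{The Operator $\cT_k(\sigma)$}\label{sec:op}

Throughout, $q=3/2$ and $\langle\bx\rangle=1+|\bx|$. Since $\omega$ is Lipschitz, compactly supported and of mean zero, we have $U\in C^{1,\alpha}$ for $\alpha<1$, $\nabla^2U\in L^q$, and
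\[
|\tU|\lesssim\langle\bx\rangle^{-2},\qquad|\nabla U|\lesssim\langle\bx\rangle^{-3}.
\]
The flow $\mathsf X_t$ of $U$ preserves area, leaves $\Sigma$ invariant, and commutes with the reflection in $y$. It moves points by at most $C|t|$. For $\Re\lambda>0$ we set
\begin{equation}\label{Pil}
\Pi_\lambda f=\lambda(\lambda+D)^{-1}f=\lambda\int_0^\infty e^{-\lambda t}f\circ\mathsf X_{-t}\,dt .
\end{equation}
This operator has norm at most $|\lambda|/\Re\lambda$ on every $L^r$, and it commutes with multiplication by bounded invariant functions. Both $\omega$ and $m$ are invariant, the latter because $\dv(mU)=\curl(m\nabla\psi)=0$. A solution of $(\lambda+D)h=0$ satisfies $h=e^{-\lambda t}h\circ\mathsf X_{-t}$. Hence
\begin{equation}\label{unique}
(\lambda+D)h=0\ \text{ and }\ \|h\|_{L^q(B_R)}=O(R^N)\text{ for some }N\quad\Longrightarrow\quad h=0 .
\end{equation}
If $P$ denotes the pressure of the pair, then
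\begin{equation}\label{ids}
Dx=\psi_y,\quad Dy=-\psi_x,\quad \omega_x=-mDy,\quad \nabla^\perp\phi\cdot\nabla\omega=-mD\phi,\quad P_x=-Da .
\end{equation}
In particular $e_0=-D(m^{1/2}y)$. Therefore $\Pi e_0=0$, and $\eta\ne0$ because $e_0\neq0$. Since $G\omega_x=\psi_x$, we get $\cK e_0=e_0$. Finally, $\langle\eta,e_0\rangle=\int y\omega_x=0$.

We now put $w=\im g$ and $\lambda=k\sigma$, and we split off the translation mode:
\begin{equation}\label{split}
\hat u=u+\frac{\xi}{k}\,U_x,\qquad \hat p=p+\frac{\xi}{k}\,P_x,\qquad \xi\in\CC .
\end{equation}
Differentiating the steady equation gives $DU_x+U_x\cdot\nabla U+\nabla P_x=0$. Thus \eqref{lin} becomes
\begin{align}
(\lambda+D)u+u\cdot\nabla U+\nabla p+\sigma\xi U_x&=0,\label{mom}\\
(\lambda+D)g+kp&=\xi Da,\label{ax}
\end{align}
together with $\dv u=kg$. No negative power of $k$ remains. We recover $u$ from $\zeta=\curl u$ and $g$ by
\begin{equation}\label{BS}
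u=\nabla^\perp\phi+k\nabla\chi,\qquad \phi=G\zeta,\qquad \nabla\chi=\frac{\bx}{2\pi|\bx|^2}*g ,
\end{equation}
so that $\Delta\chi=g$. If $\zeta,g\in L^q$ and $\zeta$ is supported in $\Sigma$, then $\nabla\phi,\nabla\chi\in L^6$ and $\nabla^2\phi,\nabla^2\chi\in L^q$. By \eqref{ids}, the curl of \eqref{mom} is
\begin{equation}\label{vort}
(\lambda+D)\zeta=mD(\phi+\sigma\xi y)-k\dv(\omega\nabla\chi).
\end{equation}
The divergence of \eqref{mom} is $k(\lambda+D)g+2\de_iU_j\de_ju_i+\Delta p=0$. Given \eqref{ax}, and for $p\in L^q$, this is equivalent to
\begin{equation}\label{press}
p=(k^2-\Delta)^{-1}\Big(2\de_i\de_j(\tU_iu_j)-2k\dv(\tU g)+k\xi\dv(aU)\Big).
\end{equation}
The following cancellation supplies the equation for $\xi$.

\begin{Lemma}\label{lem:cancel}
Let $\zeta,g\in L^q$ with $\supp\zeta\subset\Sigma$, and let $\beta\in\CC$. Suppose that \eqref{vort} holds with $\zeta+\beta\omega_x$ in place of $\zeta$ on the left-hand side, and still with $\phi=G\zeta$. Then
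\[
\beta\int m\psi_x^2=k\Big(\int ag-\sigma\int y\zeta\Big).
\]
\end{Lemma}

\begin{proof}
All terms have compact support, so we may test the equation with $y$. Using \eqref{ids} and $\int y\omega_x=0$, we find
\[
\lambda\int y\zeta+\int\psi_x\zeta+\beta\int m\psi_x^2=\int\omega_x\phi+k\int\omega\,\de_y\chi .
\]
The symmetry of $G$ gives $\int\omega_x\phi=\int\psi_x\zeta$, and Fubini's theorem gives $\int\omega\,\de_y\chi=\int ag$.
\end{proof}

Let $\cX=L^q_{\rm odd}(\Sigma)\times L^q_{\rm even}(\RR^2)\times\CC$. For $(\zeta,g,\xi)\in\cX$ and $\Re\sigma>0$, define $u$ by \eqref{BS} and $p$ by \eqref{press}, and put
\[
\tilde g=\xi(I-\Pi_\lambda)a-\sigma^{-1}\Pi_\lambda p .
\]
Since $\tU\in L^2$ and $u\in L^6$, we have $p\in L^q$. We define a bounded operator on $\cX$, holomorphic in $\sigma$, by
\begin{equation}\label{defT}
\cT_k(\sigma)\begin{pmatrix}\zeta\\ g\\ \xi\end{pmatrix}=
\begin{pmatrix}
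\zeta-(I-\Pi_\lambda)\big(m(\phi+\sigma\xi y)\big)+\sigma^{-1}\Pi_\lambda\big(\nabla\omega\cdot\nabla\chi+\omega\tilde g\big)+\omega_x\int\psi_x\zeta\\[3pt]
g-\tilde g\\[3pt]
\sigma\int y\zeta-\int ag
\end{pmatrix}.
\end{equation}

\begin{Lemma}\label{lem:equiv}
Let $k>0$ and $\Re\sigma>0$. There is a growing mode with $\lambda=k\sigma$ if and only if $\ker\cT_k(\sigma)\neq\{0\}$.
\end{Lemma}

\begin{proof}
Let $(\zeta,g,\xi)\ne0$ belong to the kernel. The second row gives \eqref{ax} and $\tilde g=g$. The first row is then the hypothesis of Lemma \ref{lem:cancel} with $\beta=\int\psi_x\zeta$, and the third row gives $\beta=0$. Hence \eqref{vort} holds. The left-hand side of \eqref{mom} therefore has zero curl and zero divergence. It lies in $L^6+W^{-1,q}$, so it vanishes, and \eqref{split} solves \eqref{lin}. If $\hat u=0$, then $g=0$ and $\zeta=-\xi\omega_x/k$. In that case $\beta=0$ forces $\xi=0$, which is a contradiction.

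It remains to check the integrability. By \eqref{lin},
\[
(k^2-\Delta)\hat p=S,\qquad S=2\de_iU_j\de_j\hat u_i=2\dv(\hat u\cdot\nabla U).
\]
Since $\nabla\hat u\in L^q$ and $\hat u\in L^6$, we have $S\in L^q$, $\langle\bx\rangle S\in L^1$ and $\int S=0$. Consequently $\hat p\in W^{2,q}\subset L^\infty$, $\langle\bx\rangle\hat p\in L^1$ and $\int\hat p=0$. By \eqref{Pil}, the function $g=-\sigma^{-1}\Pi_\lambda\hat p$ is also bounded, has mean zero, and satisfies $\langle\bx\rangle g\in L^1$. Hence $\nabla\chi\in H^1\cap L^\infty$. Next,
\[
\curl\hat u=-(\lambda+D)^{-1}\big(\hat u\cdot\nabla\omega+k\omega g\big)
\]
is supported in $\Sigma$, has mean zero, and lies in $L^6$. It follows that $\hat u\in H^1\cap L^\infty$, and then that $\curl\hat u\in L^\infty$.

Conversely, given a growing mode, choose $\xi$ in \eqref{split} so that $\int\psi_x\zeta=0$. Then \eqref{ax}--\eqref{press} hold. They give the first two rows of \eqref{defT}, and Lemma \ref{lem:cancel} with $\beta=0$ gives the third.
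\end{proof}

\section{Ergodic Projections and Resolvent Bounds}\label{sec:erg}

\begin{Lemma}\label{lem:erg}
Let $1<r<\infty$.
\begin{enumerate}[label=\emph{(\roman*)},leftmargin=*]
\item The projection $\Pi$ is bounded on $L^r$. As $k\to0$, $\Pi_{k\sigma}\to\Pi$ strongly on $L^r$, locally uniformly for $\Re\sigma>0$.
\item If $|\tU|\le c/2$ outside the disc $B_{R}$, then every invariant function in $L^r$ vanishes outside $\cD=[-R,R]\times[-3R,3R]$.
\item Every such function $s$ satisfies $\int s\psi_x=0$ and $\int sa=c\int s$. Moreover $a_\perp\ne0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
By the mean ergodic theorem, $L^r=\ker D\oplus\overline{\operatorname{Ran}D}$, and $\Pi$ is the associated projection. On $\ker D$ we have $\Pi_\lambda=I$. On the range, $\Pi_\lambda Dh=\lambda(h-\Pi_\lambda h)\to0$. Together with the uniform bound for $\Pi_{k\sigma}$, this proves (i).

The sets $\{|s|>\delta\}$ are invariant and have finite measure. By Poincar\'e's theorem, almost all of their points are recurrent in both time directions. Outside $B_R$ we have $U_1\le-c/2$ and $|U_2|\le|U_1|$. A recurrent orbit therefore stays in $|x|\le R$ and meets $B_R$. Outside $B_R$ it is monotone in $x$ with slope at most one. This proves (ii).

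The identities in (iii) are $\int sDy=\int sDx=0$. Finally, $a$ behaves at infinity like $(x^2-y^2)|\bx|^{-4}\int y\omega/2\pi$. It is not compactly supported, whereas $\Pi a$ is.
\end{proof}

By (ii) and duality, $\Pi f$ depends only on $f|_{\cD}$. We may thus apply $\Pi$ to any $f\in L^r_{\rm loc}$. Let $\cT_0(\sigma)$ be defined by \eqref{defT} with $\Pi_\lambda$ replaced by $\Pi$, and with $p$ replaced by
\begin{equation}\label{p0}
p[\zeta]=2(-\Delta)^{-1}\de_i\de_j\big(\tU_i(\nabla^\perp G\zeta)_j\big).
\end{equation}

\begin{Lemma}\label{lem:conv}
The operator $I-\cT_0(\sigma)$ is compact. As $k\to0$, $\cT_k(\sigma)\to\cT_0(\sigma)$ in operator norm, locally uniformly for $\Re\sigma>0$.
\end{Lemma}

\begin{proof}
The maps that send $(\zeta,g,\xi)$ to
\[
m\phi,\qquad \xi my,\qquad \xi a,\qquad \nabla\omega\cdot\nabla\chi,\qquad \tU\otimes\nabla^\perp\phi
\]
do not depend on $k$ and are compact from $\cX$ to $L^q$. This follows from Rellich's theorem and, for the last one, from the tail bound $\|\tU\|_{L^2(|\bx|>R)}\|\nabla\phi\|_{L^6}$. In particular $\zeta\mapsto p[\zeta]$ is compact, and so is $I-\cT_0(\sigma)$.

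The operators $k^2(k^2-\Delta)^{-1}$ and $k\nabla(k^2-\Delta)^{-1}$ are convolutions with kernels of the form $k^2E(k\bx)$, where $E\in L^1\cap L^q$. They are uniformly bounded on $L^q$, and their norms from $L^1$ to $L^q$ are $O(k^{2/3})$. Hence they tend to zero strongly on $L^q$. It follows that
\[
(k^2-\Delta)^{-1}\de_i\de_j=\big(I-k^2(k^2-\Delta)^{-1}\big)(-\Delta)^{-1}\de_i\de_j
\]
is uniformly bounded on $L^q$ and converges strongly to $(-\Delta)^{-1}\de_i\de_j$.

Strong convergence is uniform on compact sets. So in \eqref{press} the contribution of $\nabla^\perp\phi$ converges in operator norm to $p[\zeta]$. The contribution of $k\nabla\chi$ is $O(k)$. The second term of \eqref{press} is $O(k^{2/3})$, because $\|\tU g\|_{L^1}\lesssim\|g\|_{L^q}$. The third term has rank one and tends to zero. Thus the map $(\zeta,g,\xi)\mapsto p$ converges in norm to a compact map.

In \eqref{defT} and in $\tilde g$, every $\Pi_\lambda$ acts on a map that converges in norm to a compact map. Lemma \ref{lem:erg}(i) completes the proof.
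\end{proof}

\section{Reduction to a Self-Adjoint Operator}\label{sec:red}

We assume \eqref{H} in this section. An axial velocity $g$ changes the areas inside the closed streamlines and the impulse of the pair. The next lemma finds the planar equilibrium that corresponds to these changes. The number $-Y$ is the change of speed.

\begin{Lemma}\label{lem:qs}
For every even $g\in L^q$ there is a unique $(\zeta,Y)\in L^q_{\rm odd}(\Sigma)\times\CC$ such that, with $\Phi=G\zeta+Yy$ and $\zeta_0=-\Pi\dv(\omega\nabla\chi)$,
\begin{equation}\label{qs}
\zeta=m(I-\Pi)\Phi+\zeta_0,\qquad \int\psi_x\zeta=0,\qquad \int y\zeta=\int ag .
\end{equation}
It depends linearly and boundedly on $g$. If also $g\in L^2$, then $\|\zeta\|\lesssim\|g\|+\|g\|_{L^q}$.
\end{Lemma}

\begin{proof}
Write $\zeta=\zeta_0+m^{1/2}h$ with $h=m^{1/2}(I-\Pi)\Phi$. The first equation is equivalent to
\[
(I-\cK)h=Y\eta+m^{1/2}(I-\Pi)G\zeta_0 .
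\]
The right-hand side is orthogonal to $e_0$, since $\langle\eta,e_0\rangle=0$ and $\int\omega_xG\zeta_0=\int\psi_x\zeta_0=0$. The second equation says $\langle e_0,h\rangle=0$. By \eqref{H}, these two equations determine $h$ in terms of $Y$ and $\zeta_0$. Then
\begin{equation}\label{YM}
\int y\zeta=YM+\int y\zeta_0+\big\langle\eta,(I-\cK)^{-1}m^{1/2}(I-\Pi)G\zeta_0\big\rangle ,
\end{equation}
and the third equation determines $Y$.
\end{proof}

Let $\cG\subset L^2$ be the orthogonal sum of $\spn\{a_\perp\}$ and the space of even invariant functions. By Lemma \ref{lem:erg}(ii), $\cG$ embeds continuously in $L^q$. For $g\in\cG$, with $(\zeta,Y)$ as in Lemma \ref{lem:qs}, define
\begin{equation}\label{defA}
\cA g=\Pi\,p[\zeta]-Ya_\perp .
\end{equation}

To compute the pressure we use an antiderivative along $\psi$. If $s\in L^r$ is invariant, then $\curl(s\nabla\psi)=\dv(sU)=0$. So there is a unique compactly supported $\cI s\in W^{1,r}$ with $\nabla\cI s=s\nabla\psi$, and $\cI s$ is again invariant.

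\begin{Lemma}\label{lem:p}
In the setting of Lemma \ref{lem:qs}, let $\theta=\zeta_0-m\Pi\Phi$. Then
\begin{equation}\label{bern}
p[\zeta]=-\big(\nabla\psi\cdot\nabla\Phi+cY+\omega\Phi+\cI\theta\big).
\end{equation}
\end{Lemma}

\begin{proof}
The function $\theta$ is invariant, and $\zeta=m\Phi+\theta$. Hence $\nabla(\omega\Phi+\cI\theta)=\omega\nabla\Phi+\zeta\nabla\psi$. Put $v=\nabla^\perp\Phi$. Linearizing the identity $U\cdot\nabla U=\frac12\nabla|U|^2+\omega\nabla\psi$ gives
\[
Dv+v\cdot\nabla U=\nabla(\nabla\psi\cdot\nabla\Phi)+\omega\nabla\Phi+\zeta\nabla\psi .
\]
So the right-hand side $\tilde p$ of \eqref{bern} satisfies $-\Delta\tilde p=2\de_iU_j\de_jv_i=-\Delta p[\zeta]$. It is also $O(|\bx|^{-2})$ at infinity. Both functions lie in $L^q$, so they are equal.
\end{proof}

\begin{Proposition}\label{prop:A}
The operator $\cA$ is compact and self-adjoint on $\cG$, and
\begin{equation}\label{neg}
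\langle\cA a_\perp,a_\perp\rangle=-\|a_\perp\|^4/M .
\end{equation}
For $\Re\sigma>0$, the operator $\cT_0(\sigma)$ fails to be invertible if and only if $-\sigma^2$ is an eigenvalue of $\cA$.
\end{Proposition}

\begin{proof}
\emph{Compactness.} By \eqref{bern} and Lemma \ref{lem:qs}, the map $g\mapsto p[\zeta]$ is bounded from $\cG$ to $H^1(\cD)$. Hence $\cA$ is compact.

\emph{Symmetry.} The operator $\cA$ is real. Take real $g,g'\in\cG$, and mark with a prime the quantities associated with $g'$. Put $s=\Pi g$ and $\kappa=-\Pi(\nabla\chi\cdot\nabla\psi)$. Since $\omega$ and $m$ are invariant,
\[
\zeta_0=-\omega s+m\kappa,\qquad \Pi\zeta=\zeta_0 .
\]
Because $\cI s'$ and $\cI\theta$ are invariant and compactly supported, integration by parts gives
\begin{align*}
\int s'\,\nabla\psi\cdot\nabla\Phi&=\int(\cI s')\,\zeta=\int(\cI s')\,\zeta_0=\int\omega s'\,\nabla\chi\cdot\nabla\psi=-\int\omega s'\kappa,\\
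\int s'\,\cI\theta&=\int g'\,\cI\theta=-\int\theta\,\nabla\chi'\cdot\nabla\psi=\int\theta\kappa'=\int\zeta_0\kappa'-\int m\Phi\kappa' .
\end{align*}
Inserting these identities in \eqref{bern}, we obtain
\[
\int s'\,p[\zeta]=\int\big(\omega s'\kappa+\omega s\kappa'-m\kappa\kappa'\big)+\int\Phi\zeta_0'-cY\int s' .
\]
By \eqref{qs} and Lemma \ref{lem:erg}(iii),
\[
\int g'a_\perp=\int y\zeta'-c\int s',\qquad \int\Phi\zeta_0'=\int\Phi\zeta'-\int m\,(I-\Pi)\Phi\,(I-\Pi)\Phi' .
\]
Since $\Phi-Yy=G\zeta$, it follows that
\[
\int g'\cA g=\int\big(\omega s'\kappa+\omega s\kappa'-m\kappa\kappa'\big)+\int\zeta'\,G\zeta-\int m\,(I-\Pi)\Phi\,(I-\Pi)\Phi' .
\]
This expression is symmetric in $g$ and $g'$.

\emph{The negative direction.} Take $g=a_\perp$, so that $s=0$. For every invariant $f\in L^2$,
\[
\int f\kappa=-\int\nabla\cI f\cdot\nabla\chi=\int(\cI f)\,a_\perp=0 .
\]
Hence $\kappa=0$ and $\zeta_0=0$. Now \eqref{YM} gives $YM=\int aa_\perp=\|a_\perp\|^2$, and \eqref{neg} follows from \eqref{defA}.

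\emph{The kernel of $\cT_0(\sigma)$.} By Lemma \ref{lem:conv}, $\cT_0(\sigma)$ is invertible if and only if it is injective. Let $(\zeta,g,\xi)$ be in its kernel. Test the first row with $\psi_x$. Using $\Pi\psi_x=0$, $\int\omega_x\phi=\int\psi_x\zeta$ and $\int y\omega_x=0$, we get $\int\psi_x\zeta=0$. The first and third rows then say that $(\sigma\zeta,\sigma^2\xi)$ is the solution of \eqref{qs} associated with $g$. The second row becomes
\[
\sigma^2g=Ya_\perp-\Pi\,p[\sigma\zeta],\qquad Y=\sigma^2\xi .
\]
By \eqref{bern}, $p[\sigma\zeta]\in W^{1,q}_{\rm loc}\subset L^2_{\rm loc}$. Therefore $g\in\cG$ and $\cA g=-\sigma^2g$. If $g=0$, uniqueness in Lemma \ref{lem:qs} gives $\zeta=0$ and $\xi=0$. Reversing these steps turns an eigenfunction of $\cA$ into an element of the kernel.
\end{proof}

\subsection*{Proof of Theorem \ref{thm1}}
By Proposition \ref{prop:A}, the lowest eigenvalue $-\sigma_*^2$ of $\cA$ is negative, is isolated, and satisfies \eqref{rate}. Let $B$ be a small closed disc centred at $\sigma_*$, so that $\cT_0$ is invertible on $\de B$. By Lemma \ref{lem:conv}, for small $k$ the operator $\cT_k$ is invertible on $\de B$, with $\|\cT_k^{-1}\|\le C$ there.

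Suppose that, along a sequence $k\to0$, the operator $\cT_k$ is invertible on all of $B$. Then $\cT_k^{-1}$ is holomorphic on $B$, and the maximum principle gives $\|\cT_k(\sigma_*)^{-1}\|\le C$. In the limit, $\cT_0(\sigma_*)$ is injective, which is false.

So for every small $k$ there is $\sigma_k\in B$ at which $\cT_k$ is not invertible. As a small perturbation of $\cT_0(\sigma_k)$, the operator $\cT_k(\sigma_k)$ is Fredholm of index zero, and hence has a nontrivial kernel. Lemma \ref{lem:equiv} gives a growing mode with $\lambda_k=k\sigma_k$. Since $B$ is arbitrarily small, we may choose $\sigma_k\to\sigma_*$. This proves (i).

In (ii), the operators $\cT_{k_n}(\lambda_n/k_n)$ are not invertible, by Lemma \ref{lem:equiv}, and they converge in norm to $\cT_0(\sigma)$. So $\cT_0(\sigma)$ is not invertible, and Proposition \ref{prop:A} applies. \qed

\section{Verification of the Planar Condition}\label{sec:ex}

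In Subsection \ref{ss:index}, integrals are over the upper half-plane, and odd functions are identified with their restrictions to it.

\subsection{Pairs of Morse index one}\label{ss:index}
For $\phi\in\dot H^1_0(\{y>0\})$ put
\[
Q_0[\phi]=\int\big(|\nabla\phi|^2-m\phi^2\big),\qquad Q[\phi]=Q_0[\phi]+\int m(\Pi\phi)^2 .
\]
The operator $\mathcal B=m^{1/2}(I-\Pi):\dot H^1_0\to L^2$ satisfies $\cK=\mathcal B\mathcal B^*$ and $Q[\phi]=\|\nabla\phi\|^2-\|\mathcal B\phi\|^2$. Hence \eqref{H+} is equivalent to the statement that $Q\ge0$, with equality only on multiples of $\psi_x$.

The dipole \eqref{Lamb} has the form $\omega=F(\psi)$ with $F(t)=j^2t_+$ and $\gamma=0$. Its Morse index can be computed. On the mode $\sin n\vartheta$, the problem $-\Delta\phi=\tau^2\mathbf 1_{\{r<1\}}\phi$ has a decaying solution exactly when $J_{n-1}(\tau)=0$. The zeros $j_{n,l}$ of $J_n$ satisfy $j_{0,1}<j=j_{1,1}<\min\{j_{0,2},j_{2,1}\}$, and $j_{n,1}$ increases with $n$. So $Q_0$ has index one, and its kernel is spanned by $\psi_x$.

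The next lemma treats (a) and (b) together. On the core $\{\psi>\gamma\}$ define the bounded invariant function $\rho=\psi+F(\psi)/F'(\psi)$, and set $\phi_*=\bx\cdot\nabla\psi-\psi\in\dot H^1_0$.

\begin{Lemma}\label{lem:Q}
In cases \emph{(a)} and \emph{(b)} the following hold.
\begin{enumerate}[label=\emph{(\roman*)},leftmargin=*]
\item If $\int m\rho\phi=0$, then $Q_0[\phi]\ge0$, and equality implies $-\Delta\phi=m\phi$.
\item $Q\ge0$. If $Q[\phi]=0$, then $\phi=t\phi_*+\phi^\circ$ with $-\Delta\phi^\circ=m\phi^\circ$ and $m\Pi\phi=-tm\rho$. In case \emph{(b)}, $t=0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
A direct computation gives $(-\Delta-m)\phi_*=\omega+m\psi=m\rho$. Since $m\rho\,\bx\cdot\nabla\psi=\bx\cdot\nabla(\psi\omega)$,
\[
Q_0[\phi_*]=\int m\rho\phi_*=-N_*,\qquad N_*:=3\int\psi\omega+\int m\psi^2>0 .
\]
The condition $\int m\rho\phi=0$ says that $\phi$ is $Q_0$-orthogonal to the negative direction $\phi_*$. Since the index is at most one, (i) follows.

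Put $N=\int m\rho^2$. By convexity, $F(t)\le tF'(t)$ for $t>\gamma$. Hence
\[
N_*-N=\int_{\{\psi>\gamma\}}\omega\Big(\psi-\frac{F(\psi)}{F'(\psi)}\Big)\geq0,
\]
with equality in case (a) and strict inequality in case (b). Write $\phi=t\phi_*+\phi^\circ$ with $\int m\rho\phi^\circ=0$. Because $\rho$ is invariant, the Cauchy--Schwarz inequality gives $\int m(\Pi\phi)^2\ge t^2N_*^2/N$. Therefore
\[
Q[\phi]\ \ge\ Q_0[\phi^\circ]+t^2\,\frac{N_*}{N}\,(N_*-N)\ \ge\ 0 .
\]
The cases of equality give the rest of (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}(a)]
Let $Q[\phi]=0$. Then $\phi^\circ$ is a multiple of $\psi_x$, and $\rho=2\psi$. Integrating $m\Pi\phi=-2tm\psi$ gives $\int m\phi=-2t\int\omega$. On the other hand, $\int m\psi_x=0$ and $\int m\phi_*=\int(\bx\cdot\nabla\omega-\omega)=-3\int\omega$, so that $\int m\phi=-3t\int\omega$. Hence $t=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}(b)]
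Let $Q[\phi]=0$. By Lemma \ref{lem:Q},
\begin{equation}\label{ker}
-\Delta\phi=m\phi,\qquad \int m\phi=0 .
\end{equation}
The parts of $\phi$ that are odd and even in $x$ both satisfy \eqref{ker}. The odd part is a multiple of $\psi_x$. Indeed, $-\psi_x$ is a positive solution in the quadrant $\{x,y>0\}$ with zero boundary values, so it is the principal eigenfunction there, which is simple.

Suppose now that $\phi\neq0$ is even in $x$. We use a nodal argument of the kind introduced by C.-S.~Lin \cite{CSLin} for convex domains. Let $\nu(x)=\phi_y(x,0)$ and $\mu(x)=\psi_y(x,0)$. Both are continuous and even in $x$. We have $\phi=O(|\bx|^{-1})$ and $\nabla\phi=O(|\bx|^{-2})$ at infinity, and $-\Delta\psi_y=m\psi_y$. Green's formula and \eqref{ker} give
\[
\int_0^\infty\nu\,dx=0,\qquad\int_0^\infty\mu\nu\,dx=0 .
\]
By Hopf's lemma applied to $\psi_x$, the function $\mu$ is strictly decreasing on $(0,\infty)$. If $\nu$ changed sign at most once on $(0,\infty)$, then for a suitable $x_0$ the function $(\mu-\mu(x_0))\nu$ would have one sign and zero integral. This would give $\nu\equiv0$, and then $\phi\equiv0$ by unique continuation.

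So $\nu$ has alternating signs at three points $0<x_1<x_2<x_3$, and therefore at the four points $-x_2<x_1<x_2<x_3$. Two disjoint arcs in the half-plane cannot join interlaced pairs of boundary points. Hence $\phi$ has at least three nodal domains. Let $\phi_1,\phi_2$ be its restrictions to two of them. The form $Q_0$ vanishes on their span, and some nonzero combination $\tilde\phi$ satisfies $\int m\rho\tilde\phi=0$. By Lemma \ref{lem:Q}(i), $-\Delta\tilde\phi=m\tilde\phi$. But $\tilde\phi$ vanishes on the third nodal domain, which contradicts unique continuation.
\end{proof}

\subsection{Concentrated pairs}
Let $F\in C^1(\RR)$ be nondecreasing, zero on $(-\infty,0]$ and positive on $(0,\infty)$. Let $\Psi$ be a radial solution of $-\Delta\Psi=F(\Psi)$ in $\RR^2$ with $\Psi(0)>0$. Then $\Psi'<0$ for $r>0$, and $\omega_\infty=F(\Psi)$ has compact support. Put $m_\infty=F'(\Psi)$ and $\Gamma=\int\omega_\infty$. We call the profile \emph{nondegenerate} if $-\Delta\phi=m_\infty\phi$ has no nonzero bounded radial solution.

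The profile $F(t)=t_+^p$ with $p>1$ is nondegenerate, because the regular radial solution $\frac2{p-1}\Psi+r\Psi'$ is unbounded. By continuous dependence for the radial equations, so is the smooth profile $F(t)=t_+^2e^{-\delta/t}$ with $\Psi(0)=1$, for small $\delta>0$.

Existence results for concentrated pairs are well known \cite{Turkington,SVS}. We include a short construction because we need the expansions.

\begin{Proposition}\label{prop:conc}
Given a nondegenerate profile, for every large $b$ there is a vortex pair whose upper core has circulation $\Gamma$ and centroid $(0,b)$, and whose vorticity there converges uniformly, after translation, to $\omega_\infty$ as $b\to\infty$. This pair satisfies \eqref{H+}, and
\[
c=\frac{\Gamma}{4\pi b}+O(b^{-3}),\qquad M=(1+o(1))\,8\pi b^2,\qquad\|a_\perp\|^2=\frac{\Gamma^2}{2\pi}\log b+O(1).
\]
If $F$ is smooth, the pair has regular cores.
\end{Proposition}

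\begin{proof}
\emph{Step 1: the radial vortex.} Let $\cK_\infty$ be the operator \eqref{defK} for the radial vortex, acting without any parity restriction. It vanishes on radial functions. On the angular mode $n\neq0$ it is given by the positive kernel $\frac1{2|n|}(r_</r_>)^{|n|}$, multiplied by $m_\infty^{1/2}$ on both sides. For $|n|=1$, the function $m_\infty^{1/2}\Psi'$ has one sign and has eigenvalue $1$, so $1$ is the largest eigenvalue and is simple. The kernel decreases strictly with $|n|$. Hence $\cK_\infty\le I$, and the eigenvalue $1$ has eigenspace spanned by $m_\infty^{1/2}\Psi_x$ and $m_\infty^{1/2}\Psi_y$.

\emph{Step 2: existence.} Move the origin to $(0,b)$, and work in a fixed disc $B$ that contains $\supp\omega_\infty$ in its interior. From now on integrals are over $B$, and $\omega$ denotes the upper core only. Up to a constant, the image vortex contributes $H\omega$ to the stream function, where $H$ has the kernel
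\[
\frac1{4\pi}\log\frac{(x-x')^2+(2b+y+y')^2}{4b^2}=\frac{y+y'}{4\pi b}+\frac{(x-x')^2-(y+y')^2}{16\pi b^2}+O(b^{-3}).
\]
We look for $\omega\in C(\overline B)$, even in $x$, and constants $c,\gamma$ such that
\[
\omega=F(G\omega+H\omega-cy-\gamma),\qquad\int\omega=\Gamma,\qquad\int y\omega=0 .
\]
For $b=\infty$ this is solved by $\omega_\infty$ with $c=0$. The linearization there is Fredholm of index zero. An element of its kernel satisfies
\[
\zeta=m_\infty(G\zeta-\dot c\,y-\dot\gamma),\qquad \int\zeta=\int y\zeta=0 .
\]
Testing with $\Psi_y$ gives $\dot c\,\Gamma=0$. Then $\phi=G\zeta-\dot\gamma$ is a bounded solution of $-\Delta\phi=m_\infty\phi$. Its radial part vanishes by nondegeneracy. Its nonradial part is a multiple of $\Psi_y$ by Step 1, and it vanishes because $\int y\zeta=0$.

The implicit function theorem now gives a solution for large $b$. The argument of $F$ converges to $\Psi$ in $C^2(\overline B)$, so $\omega$ is supported inside $B$. Its odd extension satisfies (P1) and (P2), and it has regular cores if $F$ is smooth. We have
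\begin{equation}\label{Hy}
\de_yH\omega=\frac{\Gamma}{4\pi b}-\frac{\Gamma y}{8\pi b^2}+O(b^{-3}).
\end{equation}
The identities $\int\omega\psi_y=\int\omega\,\de_yG\omega=0$ give $c\Gamma=\int\omega\,\de_yH\omega$. This yields the expansion of $c$.

\emph{Step 3: the spectrum of $\cK$.} The streamlines in the core converge to circles, so $m^{1/2}(I-\Pi)$ converges strongly to its radial counterpart. Since $G$ is compact on $L^2(B)$ and $H\to0$, we get $\cK\to\cK_\infty$ in norm. Thus only two eigenvalues of $\cK$ approach $1$, and the others stay below $1$ uniformly. The one that is odd in $x$ equals $1$, with eigenvector $e_0$. Let $1-\epsilon$ be the one that is even in $x$.

Put $e=m^{1/2}\psi_y$, so that $\Pi e=0$. The kernel of $H$ depends on $y$ and $y'$ only through $y+y'$. Therefore
\[
(G+H)\omega_y=\de_yG\omega-\de_yH\omega=\psi_y+c-2\de_yH\omega .
\]
By \eqref{Hy},
\[
(I-\cK)e=2m^{1/2}(I-\Pi)\de_yH\omega=-\frac{\Gamma}{4\pi b^2}\,\eta+O(b^{-3}),\qquad \int e\eta=\int y\omega_y=-\Gamma .
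\]
The projection $e_1$ of $e$ on the eigenspace of $1-\epsilon$ thus satisfies $e_1=e+O(b^{-2})$, and
\[
\epsilon\int e_1^2=\int e_1\,(I-\cK)e=(1+o(1))\frac{\Gamma^2}{4\pi b^2}>0 .
\]
This proves \eqref{H+}. Adding the contributions of the two cores,
\[
M=\frac{2\big(\int\eta e_1\big)^2}{\epsilon\int e_1^2}+O(1)=(1+o(1))\,8\pi b^2 .
\]

\emph{Step 4: the norm of $a_\perp$.} At distances $1\lesssim r\le b$ from either centre, $|a|=\Gamma|\sin\vartheta|/(2\pi r)+O(r^{-2}+b^{-1})$. Elsewhere outside the cores, $|\tU|\lesssim b/(b^2+|\bx|^2)$. Hence $\|a\|^2=\frac{\Gamma^2}{2\pi}\log b+O(1)$. In Lemma \ref{lem:erg} we may take $R=O(b)$. Then $\|\Pi a\|^2=c\int_{\cD}\Pi a$ gives $\|\Pi a\|\le c|\cD|^{1/2}=O(1)$.
\end{proof}

Theorem \ref{thm2}(c) follows from Proposition \ref{prop:conc} and \eqref{rate}.

\section{Nonlinear Instability}\label{sec:nl}

We assume the hypotheses of Theorem \ref{thm3} and fix $k\in(0,k_0)$. The linearized equation for a three-dimensional vorticity perturbation $\Omega$, with velocity $v$, is
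\begin{equation}\label{linv}
\de_t\Omega+\cL\Omega=\mathcal C\Omega,\qquad \cL\Omega=D\Omega-\Omega\cdot\nabla(U,0),\qquad \mathcal C\Omega=\omega\,\de_zv-(v\cdot\nabla\omega)\,\mathbf e_z .
\end{equation}
For $n\in\ZZ$ and an integer $s\ge0$, let $\cY_n^s$ be the space of divergence-free fields $\Omega(\bx)e^{\im nkz}$, where $\Omega\in H^s$ is supported in $\Sigma$, $\Omega_1$ and $\Omega_3$ are odd, and $\Omega_2$ is even. On this space $\|v\|_{H^{s+1}}\le C_{n,s}\|\Omega\|_{H^s}$. For $n=0$ this uses $\int\Omega=0$, which follows from the parity and the divergence condition. In particular $\mathcal C$ maps $\cY_n^s$ to $\cY_n^{s+1}$, and it is compact on $\cY_n^s$.

\begin{Lemma}\label{lem:sg}
The growth bound $\gamma_n$ of \eqref{linv} on $\cY_n^s$ satisfies the following.
\begin{enumerate}[label=\emph{(\roman*)},leftmargin=*]
\item If $\gamma_n>0$, it is the real part of an eigenvalue with a smooth eigenfunction. The number $\max\{\gamma_n,0\}$ does not depend on $s$ and is at most $\|\nabla U\|_{L^\infty}$.
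\item $\gamma_0\le0$ and $\gamma_1>0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(i) All orbits in $\Sigma$ are periodic, and the period $T(\bx)$ is smooth near $\Sigma$. At the centre of a core this follows from the Morse lemma: in suitable coordinates the flow is $\dot{\mathbf z}=f(\mathbf z)\mathbf z^\perp$, with $f$ smooth and nonzero. Differentiate the identity $\mathsf X_t(\bx)=\mathsf X_{t-lT(\bx)}(\bx)$, with the integer $l$ chosen close to $t/T(\bx)$. This shows that all derivatives of $\mathsf X_t$ grow at most polynomially on $\Sigma$. Hence so does the norm of $e^{-t\cL}$ on $\cY^s_n$.

A compact perturbation of the generator does not change the essential growth bound, and a growth bound that exceeds the essential one is the real part of an eigenvalue \cite[Ch.~IV, \S2]{EN}. An eigenfunction with $\Re\lambda>0$ satisfies $\Omega=(\lambda+\cL)^{-1}\mathcal C\Omega$, so it is smooth. The energy identity for its velocity gives $\Re\lambda\le\|\nabla U\|_{L^\infty}$.

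(ii) Consider an eigenfunction with $n=0$ and $\Re\lambda>0$. Its horizontal part is annihilated by $\lambda+\cL$, so it vanishes. Its vertical part solves $(\lambda+D)\zeta=mDG\zeta$. Thus $\zeta=m^{1/2}h$, with $h=(I-\Pi_\lambda)(m^{1/2}G\zeta)$ and $\Pi h=0$. It follows that $\lambda h=-D(I-\cK)h$. Since $D$ is skew-adjoint, $\Re\lambda\,\langle h,(I-\cK)h\rangle=0$. By \eqref{H+}, $(I-\cK)h=0$, and so $h=0$. Hence $\gamma_0\le0$.

For $n=1$, let $v=(\hat u,w)e^{\im kz}$ be the growing mode of Theorem \ref{thm1}, and let $\Omega=\curl v$. It suffices to show that $\Omega\in\cY^0_1$. The right-hand side of \eqref{linv} belongs to $\cY_1^0$. Let $\widetilde\Omega\in\cY_1^0$ be its image under $(\lambda+\cL)^{-1}$. Then $(\lambda+\cL)(\Omega-\widetilde\Omega)=0$, and the vertical components agree by \eqref{unique}. Both fields are divergence-free, so the horizontal part of the difference is $\nabla^\perp h\,e^{\im kz}$, where $\nabla(h-w)\in L^2$. The equation for the difference reads $\nabla^\perp(\lambda+D)h=0$. By \eqref{unique}, $h$ is constant. Hence $\Omega=\widetilde\Omega$.
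\end{proof}

\subsection*{Proof of Theorem \ref{thm3}}
We use Grenier's scheme \cite{Grenier}. By Lemma \ref{lem:sg}, $\gamma_*=\sup_n\gamma_n$ is finite and positive. Moreover, there is a smooth eigenfunction with some $n_0\ne0$ whose eigenvalue $\lambda$ satisfies $\Lambda:=\Re\lambda>\gamma_*/2$. Let $v_1(t)$ be the real part of the corresponding velocity solution of \eqref{linv}, let $\Omega_1=\curl v_1$, and put $v_0=v_1(0)$.

For $l\ge2$, define $\Omega_l=\curl v_l$ by
\[
(\de_t+\cL-\mathcal C)\Omega_l=\sum_{i=1}^{l-1}\curl(v_i\times\Omega_{l-i}),\qquad\Omega_l(0)=0 .
\]
The source lies in a finite sum of the spaces $\cY_n^s$, for every $s$. Since $l\Lambda>\gamma_*$, Duhamel's formula and induction give $\|v_l(t)\|_{H^s}\le C_{l,s}e^{l\Lambda t}$.

Put $\epsilon(t)=\delta e^{\Lambda t}$ and $V_N=(U,0)+\sum_{l\le N}\delta^lv_l$. As long as $\epsilon(t)\le1$, the field $V_N$ solves \eqref{Euler} with an error of size $C_N\epsilon(t)^{N+1}$ in $H^3$. There is $\epsilon_N>0$ such that $\|V_N-(U,0)\|_{H^6}\le1$ whenever $\epsilon(t)\le\epsilon_N$. As long as this holds and $\|V-V_N\|_{H^3}\le1$, the standard energy estimate gives
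\[
\frac{d}{dt}\|V-V_N\|_{H^3}\le C_0\|V-V_N\|_{H^3}+C_N\epsilon(t)^{N+1},
\]
where $C_0$ does not depend on $N$.

Fix $N\ge1$ with $(N+1)\Lambda>C_0$. Since $V(0)=V_N(0)$, we obtain $\|V-V_N\|_{H^3}\le C\epsilon(t)^{N+1}$. By a continuity argument, $V$ stays smooth and this bound holds up to the time $T_\delta$ at which $\epsilon(T_\delta)=\epsilon_1$, for any sufficiently small $\epsilon_1$ independent of $\delta$. Because $n_0\neq0$, the field $v_1$ has zero average in $z$, and $\|v_1(t)\|_{L^2}=e^{\Lambda t}\|v_0\|_{L^2}$. Therefore
\[
\|V(T_\delta)-\overline V(T_\delta)\|_{L^2}\ge\epsilon_1\|v_0\|_{L^2}-C\epsilon_1^2 .
\]
For small $\epsilon_1$ the right-hand side is a positive constant $\epsilon_0$, and $T_\delta=\Lambda^{-1}\log(\epsilon_1/\delta)$. \qed

\end{document}
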